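\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ccC}{\mathscr{C}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\gep}{\varepsilon}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
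\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Cutoff for conservative Gibbs samplers]{Spectral gap and cutoff for conservative Gibbs samplers with convex potential on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each of the $n$ vertices of a graph carries a real variable, and each edge repeatedly resamples its two variables from a log-concave product law conditioned on their sum. Let $\lambda$ be the spectral gap of the associated random walk. We prove that, for every graph and every convex potential, the spectral gap of this dynamics lies between $\lambda/3$ and $\lambda$. When the slow eigenvectors of the walk are delocalized, the gap is asymptotic to $\lambda$ and the dynamics has total variation cutoff at time $\log n/(2\lambda)$. This applies to tori and boxes of any dimension and to the hypercube, and it includes the Kipnis--Marchioro--Presutti model. The potential need not be smooth, finite or strictly convex.
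\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Model and results}
We study a conservative spin system on a finite connected graph $G=(\Lambda,E)$ with $n\ge2$ vertices and a rate $c_e>0$ on each edge. The single-site potential belongs to the class $\ccC$ of functions $V:\R\to\R\cup\{+\infty\}$ such that
\begin{enumerate}[(i)]
\item $V$ is convex,
\item $0<\int e^{-V}<\infty$.
\end{enumerate}
Let $I$ be the interior of $\{V<\infty\}$ and let $p$ be the probability density proportional to $e^{-V}\ind_I$. Given $m\in I$, the configuration space is
\[
\Omega:=\Big\{\eta\in I^\Lambda:\ \sum_{x\in\Lambda}\eta_x=mn\Big\},
\]
and the equilibrium measure $\mu$ has density proportional to $\prod_x p(\eta_x)$ with respect to Lebesgue measure on $\Omega$.

Every edge $e=\{x,y\}$ carries a Poisson clock of rate $c_e$. When it rings, the pair $(\eta_x,\eta_y)$, whose sum we call $s$, is replaced by $(s/2+v,s/2-v)$, where $v$ has density
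\begin{equation}\label{eq:rho}
\rho_s(v):=\frac{p(s/2+v)\,p(s/2-v)}{(p*p)(s)},\qquad s\in 2I.
\end{equation}
The generator is $\cL=\sum_e c_e(Q_e-1)$, where $Q_e$ is the conditional expectation under $\mu$ given the variables outside $e$. It is bounded and self-adjoint on $L^2(\mu)$. We write $P_t=e^{t\cL}$, and $P_t^\eta$ for the law at time $t$ starting from $\eta$. For the exponential density $p(u)=e^{-u}\ind_{u>0}$ the sum $s$ is split uniformly, and this is the Kipnis--Marchioro--Presutti (KMP) model \cite{KMP}. The spectral gap is
\[
\gap:=\inf\big\{\mu(f(-\cL f)):\ \mu(f)=0,\ \mu(f^2)=1\big\}.
\]

Our results are expressed through the random walk that crosses $e$ at rate $c_e/2$. Its generator is $-A$, where
\[
(A\psi)_x:=\frac12\sum_{y:\{x,y\}\in E}c_{\{x,y\}}(\psi_x-\psi_y).
\]
Let $\lambda$ be the smallest positive eigenvalue of $A$. For $K\ge1$ let $\Pi_K$ be the orthogonal projection of $\R^\Lambda$ onto the eigenspaces of $A$ with eigenvalue in $[\lambda,K\lambda]$, and set
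\begin{equation}\label{eq:kappa}
\kappa_K:=\max_{x\in\Lambda}\Pi_K(x,x)\in[1/n,1].
\end{equation}
This number is small when the slow modes of the walk are few and spread out. On a vertex-transitive graph it is $\rank(\Pi_K)/n$.

\begin{theorem}\label{th:gap}
For every connected graph, all rates $(c_e)$, all $V\in\ccC$ and all $m\in I$,
\[
\max\Big\{\frac13,\ \frac1{1+10\kappa_{20}}\Big\}\,\lambda\ \le\ \gap\ \le\ \lambda .
\]
\end{theorem}

For the mixing time we take $c_e=1$ on all edges. Fix $R>0$ and define
\[
d(t):=\sup\Big\{\|P^\eta_t-\mu\|_{TV}:\ \eta\in\Omega,\ \sum_x|\eta_x-m|\le Rn\Big\},
\]
and $T(\gep):=\inf\{t\ge0:d(t)\le\gep\}$. If $I\ne\R$ and $R\ge2\operatorname{dist}(m,\partial I)$, the constraint holds on all of $\Omega$. For the KMP model, $T(\gep)$ is then the mixing time from the worst initial state.

\begin{theorem}\label{th:mix}
There is an absolute constant $C_0$ with the following property. Given $V\in\ccC$, $m\in I$, $R>0$ and $\gep\in(0,1)$, there is $n_0$ such that, for every connected graph with unit rates and $n\ge n_0$ vertices and every $K\in[1,\log n]$,
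\begin{equation}\label{eq:main}
\big|2\lambda\,T(\gep)-\log n\big|\le C_0\Big(\frac{\log n}{K}+\log(n\kappa_K)+\log\log n\Big).
\end{equation}
In particular, along any sequence of graphs such that $\kappa_K=n^{-1+o(1)}$ for each fixed $K$,
\[
T(\gep)\sim\frac{\log n}{2\lambda}\qquad\text{for all }\gep\in(0,1).
\]
\end{theorem}

Thus such graphs exhibit cutoff, at a time which depends neither on $V$ nor on $m$. The main examples are the following.

\begin{corollary}\label{cor:tori}
Let $G$ be the torus $(\Z/L\Z)^d$ with $L\ge3$ or the box $\{1,\dots,L\}^d$ with $L\ge2$, with unit rates, so that $\lambda$ equals $1-\cos(2\pi/L)$ or $1-\cos(\pi/L)$ respectively. Fix $V,m,R,\gep$. If $n=L^d\to\infty$ in any manner, then $\gap\sim\lambda$ and $T(\gep)\sim\log n/(2\lambda)$. If $d$ is fixed, then $\gap=(1-O(1/n))\lambda$ and
\[
T(\gep)=
\begin{cases}
\dfrac{d}{4\pi^2}L^2\log L+O(L^2\log\log L)&\text{on the torus},\\[8pt]
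\dfrac{d}{\pi^2}L^2\log L+O(L^2\log\log L)&\text{on the box}.
\end{cases}
\]
\end{corollary}

\begin{remark}\label{rem:complete}
The identity $\gap=\lambda$ fails on general graphs. For the KMP model on the complete graph, $\sum_x\eta_x^2$ minus its mean is an eigenfunction of $-\cL$ with eigenvalue $(n+1)/3$, while $\lambda=n/2$. So the constant $1/3$ in Theorem \ref{th:gap} cannot be raised above $2/3$. We do not determine the optimal constant.
\end{remark}

\begin{remark}
Convexity is the only structural assumption on $V$. Hard constraints, affine pieces and arbitrarily fast growth are all allowed. On the other hand, the proof needs continuous spins, and it says nothing about log-concave laws on $\Z$.
\end{remark}

\subsection{Related works}
The starting point is the paper \cite{CLL22} of Caputo, Labb\'e and Lacoin on one-dimensional $\nabla\varphi$ interfaces. The increments of their interface follow the above dynamics on a path. For convex potentials of polynomial growth they show that $\gap=\lambda$ and that cutoff occurs at $\log n/(2\lambda)$. Their key idea has two parts. The two-site law is symmetric whatever the potential, so that linear observables solve the heat equation. Convexity makes the coupling by inverse distribution functions monotone, so that these observables control the distance between two copies. The same authors had treated gamma laws on the path in \cite{CLL20}, sharpening a result of Randall and Winkler \cite{RW1}. These proofs order configurations through their height functions. On a general graph there is no height function, and two distinct configurations with the same total mass are never ordered.

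Beyond the path, the sharpest results known to us concern models with an algebraic structure. For the exclusion process the gap equals that of the walk on every graph \cite{CLR}. Its cutoff was proved in one dimension by Lacoin \cite{Lac1,Lac2} and recently on tori of any dimension by Hermon, Kozma and Salez \cite{HKS}; see also \cite{JChen}. Quattropani and Sau \cite{QS} obtained a gap identity and cutoff for binomial splitting, by duality with the averaging process \cite{AL}. For the KMP model, the mixing time was studied on the cycle in \cite{RW2}. Smith \cite{Smi13,Smi14} proved upper bounds of order $\lambda^{-1}\log n$ on Cayley graphs and on the complete graph. Kim, Quattropani and Sau \cite{KQS} compared the gap of the KMP model and of related exchange models with $\lambda$ on arbitrary graphs. For the exponential law their constant is better than our $1/3$. Their method relies on the invariance of spaces of polynomials, which fails for a general potential.

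Without duality, Caputo \cite{Cap} reduced the gap on the complete graph to a three-site problem, and Sasada \cite{Sas} transferred such bounds to lattice boxes at the cost of a constant factor. Hermon and Salez \cite{HS} compared zero-range processes on arbitrary graphs with their mean-field versions. We know of no earlier bound that is uniform over graphs and convex potentials, and of no earlier proof of cutoff on a torus or box of dimension $d\ge2$, even for the KMP model.

We keep both parts of the idea of \cite{CLL22} and replace the order on heights by a second moment comparison. Under the monotone coupling, the discrepancy on an edge is split in random proportions whose mean is $1/2$. We show that these proportions never fluctuate more than they do for the exponential law (Lemma \ref{lem:quantile}). This sharpens Efron's monotonicity theorem \cite{Efr}, and it lets us apply the two-particle structure of the KMP model to every convex potential.

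Several other ingredients are borrowed. The dual equation of Section \ref{sec:moments} is the second moment equation of the hidden parameter model of \cite{DFG,KQS}, and the bound \eqref{eq:S1} is the variance decay used in \cite{KQS}. The lower bound follows Wilson's method \cite{Wil}, and the passage from contraction to spectral gap is classical \cite{MFChen}. The coupling along a spanning tree adapts Smith's non-Markovian coupling \cite{Smi14}. Shifting the noise to cancel the slow modes, and leaving the others to dissipation, is an idea from the ergodic theory of stochastic PDEs \cite{HM}.

\subsection{Overview}
Section \ref{sec:tools} contains the coupling, the second moment comparison and some estimates on the law $\rho_s$. It ends with the deduction of Corollary \ref{cor:tori}. The lower bound on $T(\gep)$ is proved in Section \ref{sec:lower}. Section \ref{sec:first} proves Theorem \ref{th:gap} and an upper bound $T(\gep)\le28\lambda^{-1}\log n$ valid on all graphs. In Section \ref{sec:upper} we reach the sharp constant by steering one copy towards the other.

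Below, $C$ denotes a constant that depends only on $(V,m,R)$ and may change from line to line. The phrase ``for large $n$'' refers to a threshold that depends only on $(V,m,R,\gep)$.

\section{Main tools}\label{sec:tools}

\subsection{Linear observables}
We write $\|\cdot\|$ for the Euclidean norm on $\R^\Lambda$, $\Pi$ for the projection onto vectors of zero sum, and $\preceq$ for the order on symmetric matrices. Orient each edge $e=\{x,y\}$ arbitrarily and set
\[
a_e:=\ind_x+\ind_y,\qquad b_e:=\ind_x-\ind_y,\qquad\text{so that}\quad A=\frac12\sum_ec_e\,b_eb_e^\tp .
\]
An update of $e$ with outcome $v$ replaces $\eta$ by $\eta+(v-\frac12\langle b_e,\eta\rangle)b_e$. Since $\rho_s$ is even,
\begin{equation}\label{eq:heat}
\cL\langle\psi,\cdot\rangle=-\langle A\psi,\cdot\rangle,\qquad\psi\in\R^\Lambda .
\end{equation}
The following facts are immediate from the definitions:
\begin{equation}\label{eq:basic}
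\rank\Pi_K\le n\kappa_K,\qquad\|\Pi_Kw\|^2\le\kappa_K\|w\|_1^2,\qquad A\succeq K\lambda(\Pi-\Pi_K).
\end{equation}
For unit rates we also have $\lambda\ge1/(2n^2)$. Indeed, a unit vector of zero sum varies by at least $n^{-1/2}$ along some path with fewer than $n$ edges.

\subsection{The quantile coupling}
The density $\rho_s$ is even and log-concave, so its maximum is
\[
M(s):=\rho_s(0).
\]
Let $q_s:(0,1)\to\R$ be its inverse distribution function. Then $q_s(1-u)=-q_s(u)$.

\begin{lemma}\label{lem:quantile}
For all $s,s'\in2I$ and $u\in(0,1)$,
\[
|q_{s'}(u)-q_s(u)|\le\big|u-\tfrac12\big|\,|s'-s| .
\]
\end{lemma}

Equality holds for the exponential law, where $q_s(u)=(u-\frac12)s$.

\begin{proof}
Convolving $p$ with a centered Gaussian density gives a smooth positive log-concave density which, together with its derivative, decays exponentially. As the variance of the Gaussian tends to zero, this density converges to $p$ in $L^2$ and pointwise on $I$. Hence the corresponding $\rho_s$ converges in $L^1$, and $q_s(u)$ and $M(s)$ converge too. So we may assume that $p=e^{-V}$ is such a convolution. By symmetry we take $u>1/2$.

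For $x>0$ let $F(s,x):=\int_{-x}^x\rho_s$, so that $F(s,q_s(u))=2u-1$. Define
\[
g_\pm(v):=\tfrac12\big[V'(s/2+|v|)\pm V'(s/2-|v|)\big].
\]
Differentiating \eqref{eq:rho} gives $\partial_sF=-\cov(\ind_{|v|\le x},g_+)$, where the covariance is taken under $\rho_s$. By convexity, both $g_-+g_+$ and $g_--g_+$ are nondecreasing functions of $|v|$. They are therefore negatively correlated with $\ind_{|v|\le x}$, and
\[
|\partial_sF|\le-\cov(\ind_{|v|\le x},g_-).
\]
On $v>0$ we have $\rho_s'=-2g_-\rho_s$. Thus $\int_{-x}^xg_-\rho_s=\rho_s(0)-\rho_s(x)$ and $\int g_-\rho_s=\rho_s(0)$, which gives
\[
|\partial_sF|\le\rho_s(x)-(1-F)\rho_s(0)\le F\rho_s(x).
\]
Since $\partial_xF=2\rho_s(x)$, we obtain $|\partial_sq_s(u)|\le F/2=u-\frac12$.
\end{proof}

In the \emph{quantile coupling}, two copies $X,Y$ of the dynamics use the same clocks, and each ring comes with a fresh uniform variable $U$ on $(0,1)$. When $e$ rings, the outcomes are $q_s(U)$ for $X$ and $q_{s'}(U)$ for $Y$, where $s=\langle a_e,X\rangle$ and $s'=\langle a_e,Y\rangle$. Put
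\begin{equation}\label{eq:xi}
\xi:=\frac{q_{s'}(U)-q_s(U)}{s'-s}\qquad(\xi:=0\text{ if }s=s').
\end{equation}
The difference $Z=Y-X$ jumps by $(-\frac12\langle b_e,Z\rangle+\xi\langle a_e,Z\rangle)b_e$. The variable $\xi$ has mean zero by symmetry, and $|\xi|\le|U-\frac12|$ by Lemma \ref{lem:quantile}. We shall use nothing else about $Z$. Section \ref{sec:upper} needs an additional forcing term, which we include now.

\begin{definition}\label{def:split}
Let $w\in\R^\Lambda$ have zero sum, and let $J=(J_e(t))_{e\in E,t\ge0}$ be deterministic, measurable and bounded. A \emph{splitting process} with initial value $w$ and current $J$ is a process $Z$ with $Z_0=w$ that moves only at the rings. When $e$ rings at time $t$, it jumps by $\Delta\,b_e$, where
\[
\Delta=-\tfrac12\langle b_e,Z_{t-}\rangle+\xi\langle a_e,Z_{t-}\rangle+\zeta .
\]
Here $\xi$ and $\zeta$ are functions of $t$, $e$, the strict past and the fresh variable $U$, such that
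\[
|\xi|\le|U-\tfrac12|,\qquad\int_0^1\xi\dd U=0,\qquad|\zeta|\le11|J_e(t)|,\qquad\int_0^1\zeta\dd U=J_e(t).
\]
\end{definition}

A jump increases $\|Z\|_1$ by at most $2|\zeta|$, so all moments of $Z_t$ are finite.

\subsection{Comparison of second moments}\label{sec:moments}
We use two sets of parameters:
\[
(\alpha,\beta,\chi)=\big(\tfrac14,\tfrac1{12},1\big)\quad\text{(\emph{plain})},\qquad
(\alpha,\beta,\chi)=\big(\tfrac3{10},\tfrac1{10},2\big)\quad\text{(\emph{enlarged})}.
\]
Both satisfy
\begin{equation}\label{eq:param}
\tfrac12-\alpha+\beta=(1+\chi)\big(\tfrac12-\alpha-\beta\big).
\end{equation}
For a symmetric matrix $S$ with diagonal part $\diag S$, define
\begin{align*}
\cF S&:=-AS-SA+\sum_ec_e\big(\alpha\,b_e^\tp Sb_e+\beta\,a_e^\tp Sa_e\big)\,b_eb_e^\tp,\\
\cG S&:=-AS-SA+\sum_ec_e\,(b_e^\tp Sb_e)\big(\alpha\,b_eb_e^\tp+\beta\,a_ea_e^\tp\big),\\
\cJ S&:=S+\chi\diag S .
\end{align*}
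Note that $\cJ^{-1}S=S-\frac\chi{1+\chi}\diag S$, so $\cJ^{-1}S\preceq S$ whenever $S\succeq0$. With the plain parameters, $\cF$ governs the second moments of the KMP model, and the next identity expresses the reversibility of its two-particle dual.

\begin{lemma}\label{lem:algebra}
The maps $e^{t\cF}$, $e^{t\cG}$ and $\cJ$ preserve the order $\preceq$, and $\cF\cJ=\cJ\cG$.
\end{lemma}

\begin{proof}
The claim on $\cJ$ is clear. The map $S\mapsto e^{-tA}Se^{-tA}$ preserves the order, and so do the sums over $e$ that appear in $\cF$ and $\cG$. The Lie product formula gives the claim on the two semigroups.

By linearity, it suffices to check the identity for a single edge $e=\{x,y\}$ with $c_e=1$. Entries with no index in $e$ vanish on both sides. For $z\notin e$, the $(x,z)$ entry is $\frac12(S_{yz}-S_{xz})$ on both sides. Now write $\sigma=S_{xx}+S_{yy}$ and $\delta=\frac12(S_{xx}-S_{yy})$. A direct computation gives
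\begin{align*}
(\cF S)_{xy}&=(\tfrac12-\alpha-\beta)\sigma-2(\tfrac12-\alpha+\beta)S_{xy},&
(\cF S)_{xx}&=-\delta-(\cF S)_{xy},\\
(\cG S)_{xy}&=(\tfrac12-\alpha+\beta)(\sigma-2S_{xy}),&
(\cG S)_{xx}&=-\delta-(\tfrac12-\alpha-\beta)(\sigma-2S_{xy}).
\end{align*}
Applying $\cJ$ multiplies $\sigma$ and $\delta$ by $1+\chi$ and leaves $S_{xy}$ unchanged. By \eqref{eq:param}, $(\cF\cJ S)_{xy}=(\cG S)_{xy}$ and $(\cF\cJ S)_{xx}=(1+\chi)(\cG S)_{xx}$. The roles of $x$ and $y$ are symmetric.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $Z$ be a splitting process, and put $z_t=\E Z_t$ and $f_t=\sum_ec_eJ_e(t)b_e$. Use the enlarged parameters, or either set if $J\equiv0$. Let $\Theta_t$ solve
\begin{equation}\label{eq:Theta}
\dot\Theta=\cG\Theta+\cJ^{-1}\Big(fz^\tp+zf^\tp+726\sum_ec_eJ_e^2\,b_eb_e^\tp\Big),\qquad\Theta_0=\cJ^{-1}(ww^\tp).
\end{equation}
Then $\dot z=-Az+f$, and
\[
\E[Z_tZ_t^\tp]\preceq\cJ\Theta_t,\qquad\E\|Z_t\|^2\le(1+\chi)\tr(\Pi\Theta_t).
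\]
\end{lemma}

\begin{proof}
Let $\Delta_e$ be the value $\Delta$ would take if $e$ rang at time $t$, and let $\Sigma_t=\E[Z_tZ_t^\tp]$. The compensation formula gives $\dot z=-Az+f$ and, for almost every $t$,
\[
\dot\Sigma=-A\Sigma-\Sigma A+fz^\tp+zf^\tp+\sum_ec_e\,\E[\Delta_e^2]\,b_eb_e^\tp .
\]
If $J\equiv0$, then $\E[\Delta_e^2]\le\frac14b_e^\tp\Sigma b_e+\frac1{12}a_e^\tp\Sigma a_e$, because $\xi$ is centered and $\int_0^1(U-\frac12)^2\dd U=\frac1{12}$. In general, the inequality $(u+v)^2\le\frac65u^2+6v^2$ gives
\[
\E[\Delta_e^2]\le\tfrac3{10}\,b_e^\tp\Sigma b_e+\tfrac1{10}\,a_e^\tp\Sigma a_e+726J_e^2 .
\]
Hence $\dot\Sigma\preceq\cF\Sigma+N$, where $N$ is the matrix in parentheses in \eqref{eq:Theta}. By Lemma \ref{lem:algebra}, $\widehat\Sigma:=\cJ\Theta$ solves the same relation with equality and has the same initial value. Duhamel's formula and order preservation yield $\Sigma_t\preceq\widehat\Sigma_t$.

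The vectors $w$, $f$ and $b_e$ have zero sum and $A\ind=0$, so $\ind^\tp\widehat\Sigma_t\ind=0$ for all $t$. This reads $\ind^\tp\Theta_t\ind=-\chi\tr\Theta_t$, and therefore $\tr(\Pi\Theta_t)=(1+\chi/n)\tr\Theta_t$. It follows that
\[
0\le\tr\Sigma_t\le\tr\widehat\Sigma_t=\frac{1+\chi}{1+\chi/n}\tr(\Pi\Theta_t),
\]
which proves the last assertion.
\end{proof}

The advantage of $\cG$ over $\cF$ is that its noise term involves only gradients, so it satisfies an energy inequality.

\begin{lemma}\label{lem:decay}
Let $S\succeq0$ and $S_t=e^{t\cG}S$. Let $\psi$ be a unit vector with $A\psi=\lambda\psi$. With the plain parameters,
\begin{align}
\tr(\Pi S_t)&\le e^{-2\lambda t/3}\tr S,\label{eq:S1}\\
\psi^\tp(\cJ S_t)\psi&\le e^{-2\lambda t}\,\psi^\tp S\psi+4\kappa_1\tr S.\label{eq:S2}
\end{align}
With either set of parameters, for $K\ge20$ and $\lambda_K:=\lambda/(1+10\kappa_K)$,
\begin{equation}\label{eq:S3}
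\tr(\Pi S_t)\le2\big(\tr(\Pi_KS)+10\kappa_K\tr S\big)e^{-2\lambda_Kt}+e^{-2K\lambda t/5}\tr S .
\end{equation}
\end{lemma}

\begin{proof}
Put $D(t):=\tr(AS_t)=\frac12\sum_ec_eb_e^\tp S_tb_e\ge0$. For a symmetric matrix $N$ commuting with $A$,
\begin{equation}\label{eq:N}
\frac{\mathrm d}{\mathrm dt}\tr(NS_t)=-2\tr(NAS_t)+\sum_ec_e(b_e^\tp S_tb_e)\big(\alpha\,b_e^\tp Nb_e+\beta\,a_e^\tp Na_e\big).
\end{equation}
If $N$ is $\Pi$ or the identity, the right side is at most $-(2-4\alpha-4\beta)D$. The coefficient $2-4\alpha-4\beta$ equals $2/3$ for the plain parameters and $2/5$ for the enlarged ones. As $D\ge\lambda\tr(\Pi S_t)$, this proves \eqref{eq:S1}. In the plain case it also gives $\tr S_t\le\tr S$ and $\int_0^\infty D\le\frac32\tr S$.

Since $\beta\le\alpha$, for $N\succeq0$ and $e=\{x,y\}$ we have
\[
\alpha\,b_e^\tp Nb_e+\beta\,a_e^\tp Na_e\le2\alpha(N_{xx}+N_{yy}).
\]
Take $N=\psi\psi^\tp$, whose diagonal is at most $\kappa_1$. In the plain case \eqref{eq:N} gives $\frac{\mathrm d}{\mathrm dt}\psi^\tp S_t\psi\le-2\lambda\psi^\tp S_t\psi+2\kappa_1D$. Together with $\psi^\tp(\diag S_t)\psi\le\kappa_1\tr S$, this proves \eqref{eq:S2}.

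Finally let $\kappa=\kappa_K$, $h=\tr(\Pi S_t)$ and $\ell=\tr(\Pi_KS_t)\le h$. By \eqref{eq:N} and \eqref{eq:basic},
\[
\dot h\le-\tfrac25D,\qquad\dot\ell\le-2\lambda\ell+3\kappa D,\qquad D\ge K\lambda(h-\ell).
\]
The function $\Psi:=\ell+10\kappa h=(1+10\kappa)\ell+10\kappa(h-\ell)$ therefore satisfies
\[
\dot\Psi\le-2\lambda\ell-\kappa K\lambda(h-\ell)\le-2\lambda_K\Psi,
\]
where we used $K\ge20$. So $\ell(t)\le\Psi(0)e^{-2\lambda_Kt}$. With $k:=2K\lambda/5\ge8\lambda$ we have $\dot h\le-k(h-\ell)$, whence
\[
h(t)\le e^{-kt}h(0)+\frac{k}{k-2\lambda_K}\Psi(0)e^{-2\lambda_Kt}.
\]
This implies \eqref{eq:S3}.
\end{proof}

\begin{proposition}\label{prop:contract}
Let $Z=Y-X$ under the quantile coupling, started from two points of $\Omega$ with difference $w$. For $t\ge0$, $K\ge20$ and $\psi$ as above,
\begin{align}
\E\|Z_t\|^2&\le2e^{-2\lambda t/3}\|w\|^2,\label{eq:C1}\\
\E\|Z_t\|^2&\le\big(44\kappa_Ke^{-2\lambda_Kt}+2e^{-2K\lambda t/5}\big)\|w\|_1^2,\label{eq:C2}\\
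\E\big(\langle\psi,Z_t\rangle-e^{-\lambda t}\langle\psi,w\rangle\big)^2&\le4\kappa_1\|w\|^2.\label{eq:C3}
\end{align}
\end{proposition}

\begin{proof}
The process $Z$ is a splitting process with $J\equiv0$. Apply Lemma \ref{lem:compare} with the plain parameters, and note that $\Theta_t\preceq e^{t\cG}(ww^\tp)$. The three bounds follow from \eqref{eq:S1}, \eqref{eq:S3} and \eqref{eq:S2} respectively. For the second we use \eqref{eq:basic}, and for the third $\E\langle\psi,Z_t\rangle=e^{-\lambda t}\langle\psi,w\rangle$.
\end{proof}

\subsection{Equilibrium marginals}
Multiplying $p(u)$ by $e^{\theta u}$ changes neither $\mu$ nor $\rho_s$. The function $\theta\mapsto\int e^{\theta(u-m)}p(u)\dd u$ is finite on an open interval, because an integrable log-concave function has exponential tails. It diverges at both ends of that interval, because $m\in I$. At its minimum the tilted density has mean $m$. So we assume from now on that $p$ has mean $m$.

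\begin{lemma}\label{lem:eq}
For large $n$ and $x\ne y$, the density of $(\eta_x,\eta_y)$ under $\mu$ is at most $2\,p\otimes p$. Moreover $\mu(\|\eta-m\ind\|^2)\le Cn$, and $\mu(\langle\psi,\eta\rangle^2)\le C$ for every unit vector $\psi$ of zero sum.
\end{lemma}

\begin{proof}
The density in question is $p(u)p(v)\,p^{*(n-2)}(mn-u-v)/p^{*n}(mn)$. As $p$ is bounded and has finite variance, the local limit theorem \cite[Chapter VII]{Pet} states that $\sqrt k\,p^{*k}(km+y\sqrt k)$ converges, uniformly in $y$, to a centered Gaussian density. This gives the first claim, and hence $\var_\mu(\eta_x)\le C$. By exchangeability and the constraint on the sum, $\eta$ has mean $m\ind$ and covariance matrix $\frac n{n-1}\var_\mu(\eta_x)\Pi$. The other two claims follow.
\end{proof}

\subsection{Estimates on the two-site law}
We need three facts about $\rho_s$. The first says that it depends continuously on $s$. Let $\nu_{s,h}$ be the law of $s/2+v+h$ when $v$ has density $\rho_s$.

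\begin{lemma}\label{lem:tv}
For $s,s'\in2I$ and $h\in\R$,
\[
\|\nu_{s,h}-\nu_{s',0}\|_{TV}\le\big(|h|+|s-s'|\big)M(s).
\]
\end{lemma}

The second says that $\rho_s$ is rarely very concentrated at equilibrium. We abbreviate $M_e(\eta):=M(\langle a_e,\eta\rangle)$.

\begin{lemma}\label{lem:tail}
For large $n$, every edge $e$ and every $u>0$, we have $\mu(M_e>u)\le Cu^{-2}$. Consequently, for $j\in(0,1]$,
\[
\mu(M_e)\le C,\qquad\mu\big(\min\{j^2M_e^2,1\}\big)\le Cj^2\big(1+\log(1/j)\big).
\]
\end{lemma}

The third says that the mean of $\rho_s$ can be moved at a quadratic cost in relative entropy, which we denote by $H(\cdot\,|\,\cdot)$.

\begin{lemma}\label{lem:push}
Let $s\in2I$ and $J\in\R$ satisfy $|J|M(s)\le1/100$. There is a function $\zeta_{s,J}:\R\to\R$, measurable in all its arguments, with
\[
|\zeta_{s,J}|\le11|J|,\qquad\int\zeta_{s,J}\,\rho_s=J,
\]
and with the following property. The map $v\mapsto v-\zeta_{s,J}(v)$ preserves $\{\rho_s>0\}$, and the image $\widetilde\rho$ of $\rho_s$ under it satisfies $H(\rho_s\,|\,\widetilde\rho)\le CJ^2M(s)^2$.
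\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:tv}]
As $\rho_s$ is unimodal, $\|\nu_{s,h}-\nu_{s,0}\|_{TV}\le|h|M(s)$. It remains to treat $h=0$. By the approximation used for Lemma \ref{lem:quantile}, we may assume $p>0$. The ratio of the densities of $\nu_{s',0}$ and $\nu_{s,0}$ at $u$ is proportional to $p(s'-u)/p(s-u)$, which is monotone in $u$. So their total variation distance is the largest difference between their distribution functions. By Lemma \ref{lem:quantile}, their quantiles differ by at most $|s-s'|$. As the density of $\nu_{s,0}$ is at most $M(s)$, that difference is at most $|s-s'|M(s)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Suppose that $M(s)>u$ and let $h=1/u$. Then $2h\rho_s(h)\le1$, so $\rho_s(h)\le\rho_s(0)/2$. Also $(p*p)(s)=p(s/2)^2/M(s)$. Hence
\[
(p*p)(s)\ind_{M(s)>u}\le\frac2u\big[p(s/2)^2-p(s/2+h)\,p(s/2-h)\big].
\]
This holds for all $s$, because the bracket is nonnegative by log-concavity. The integral of the right side over $s$ is
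\[
\frac2u\,\|p(\cdot+h)-p(\cdot-h)\|_{L^2}^2\le\frac2u\,\|p\|_\infty\cdot4h\|p\|_\infty=\frac{8\|p\|_\infty^2}{u^2},
\]
where we used that $p$ is unimodal. Lemma \ref{lem:eq} gives the tail bound, and the other two bounds follow by integration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:push}]
Write $M=M(s)$ and $r=1/(4M)$. For $v\in[0,r]$ we have $\int_v^\infty\rho_s\ge1/4$. If $-g$ is the right derivative of $\log\rho_s$ at $v$, log-concavity gives $g\int_v^\infty\rho_s\le\rho_s(v)$, so $0\le g\le4M$. Thus $\log\rho_s$ is $4M$-Lipschitz on $[-r,r]$, and $\rho_s\ge M\exp(-1)$ there. The function $\phi(v)=(1-|v|/r)_+$ therefore has $\int\phi\rho_s\ge\exp(-1)/4\ge1/11$.

Set $\zeta=J\phi/\int\phi\rho_s$. Then $|\zeta|\le11|J|$ and $|\zeta'|\le44|J|M\le1/2$. The map $v\mapsto\tilde v=v-\zeta(v)$ is an increasing bijection of $[-r,r]$ and is the identity elsewhere. For almost every $v\in[-r,r]$,
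\[
\Big|\log\frac{\widetilde\rho(\tilde v)}{\rho_s(\tilde v)}\Big|=\Big|\log\frac{\rho_s(v)}{\rho_s(\tilde v)(1-\zeta'(v))}\Big|\le132|J|M\le2 .
\]
It follows that $H(\rho_s\,|\,\widetilde\rho)\le\int(\rho_s/\widetilde\rho-1)^2\,\widetilde\rho\le CJ^2M^2$.
\end{proof}

\subsection{Slow modes of tori and boxes}
\begin{proof}[Proof of Corollary \ref{cor:tori} assuming Theorems \ref{th:gap} and \ref{th:mix}]
On the torus, $A$ is diagonalized by the characters, indexed by integer vectors $k$ with $-L/2<k_i\le L/2$. The eigenvalues are $\sum_i(1-\cos(2\pi k_i/L))$. On the box the eigenvalues are $\sum_i(1-\cos(\pi k_i/L))$ with $0\le k_i<L$. The corresponding unit eigenvector is a product of cosines, and its square is at most $2^{\#\{i:k_i\ne0\}}/n$.

Since $2\theta^2/\pi^2\le1-\cos\theta\le\theta^2/2$ on $[0,\pi]$, an eigenvalue at most $K\lambda$ has $\|k\|^2\le3K$. In both cases we get
\[
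n\kappa_K\le\#\{k\in\Z^d:\|k\|^2\le3K\}\le\min\big\{(2d+1)^{3K},\ (2\sqrt{3K}+1)^d\big\}.
\]
As $d\le\log_2n$, the first bound shows that $\kappa_K=n^{-1+o(1)}$ for fixed $K$. For fixed $d$ we use the second bound, with $K=20$ in Theorem \ref{th:gap} and $K=\log n$ in Theorem \ref{th:mix}.
\end{proof}

\section{Lower bound on the mixing time}\label{sec:lower}

From now on the rates are equal to one, except in Section \ref{sec:gap}.

\begin{proposition}\label{prop:lower}
For large $n$ and all $t\ge0$,
\[
d(t)\ge1-Cn\kappa_1^2\,e^{2\lambda t}.
\]
Consequently, for large $n$ and all $K\ge1$,
\begin{equation}\label{eq:lower}
2\lambda\,T(\gep)\ge\log n-2\log(n\kappa_K)-\log\log n .
\end{equation}
\end{proposition}

The distinguishing statistic is a slowest linear observable. We bound its fluctuations out of equilibrium by coupling with a stationary copy.

\begin{proof}
Let $\psi$ be a unit vector with $A\psi=\lambda\psi$, so that $\psi_x^2\le\kappa_1$ for all $x$. Choose $\delta\in(0,R]$ with $[m-\delta,m+\delta]\subset I$. Then $\eta:=m\ind+\delta\kappa_1^{-1/2}\psi$ is an admissible initial condition. Run the quantile coupling from $Y_0=\eta$ and $X_0\sim\mu$. By Lemma \ref{lem:eq} and $\kappa_1\ge1/n$, we have $\E\|Z_0\|^2\le Cn$.

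With $B:=\delta\kappa_1^{-1/2}e^{-\lambda t}$,
\[
\langle\psi,Y_t\rangle-B=\langle\psi,X_t\rangle-e^{-\lambda t}\langle\psi,X_0\rangle+\big(\langle\psi,Z_t\rangle-e^{-\lambda t}\langle\psi,Z_0\rangle\big).
\]
Lemma \ref{lem:eq} and \eqref{eq:C3} show that the right side has second moment at most $Cn\kappa_1$. By Chebyshev's inequality,
\[
\P\big(\langle\psi,Y_t\rangle\le B/2\big)+\mu\big(\langle\psi,\cdot\rangle>B/2\big)\le Cn\kappa_1/B^2 .
\]
This is the first claim. Since $d$ is nonincreasing and $\kappa_1\le\kappa_K$, it implies \eqref{eq:lower}.
\end{proof}

\section{The spectral gap and a rough upper bound}\label{sec:first}

For a probability measure $\nu$ on $\Omega$ and $r>0$, set
\[
D_r(\nu):=\inf\P(\|Y-X\|>r),
\]
where the infimum is over all couplings of $X\sim\mu$ and $Y\sim\nu$. Let $G_t$ be the graph on $\Lambda$ formed by the edges that have rung by time $t$. The main result of this section says that two very close configurations can be merged as soon as $G_t$ is connected.

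\begin{proposition}\label{prop:merge}
For large $n$, all $t\le n^3$ and all $\nu$,
\[
\|\nu P_t-\mu\|_{TV}\le D_{n^{-7}}(\nu)+\P(G_t\text{ is disconnected})+Cn^{-1/2}.
\]
\end{proposition}

We first settle the spectral gap, which needs only Proposition \ref{prop:contract}. We then derive a bound on the mixing time from Proposition \ref{prop:merge}, whose proof closes the section.

\subsection{Proof of Theorem \ref{th:gap}}\label{sec:gap}
The measure $\mu$ is log-concave, so it has finite second moments. If $A\psi=\lambda\psi$ with $\psi\ne0$, then $\langle\psi,\cdot\rangle$ is a nonconstant eigenfunction by \eqref{eq:heat}. Hence $\gap\le\lambda$.

Let $\gamma$ be either $\lambda/3$ or $\lambda/(1+10\kappa_{20})$, and let $g$ be a bounded Lipschitz function on $\Omega$. Run the quantile coupling from two independent samples of $\mu$. By \eqref{eq:C1}, or by \eqref{eq:C2} with $K=20$,
\[
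\var_\mu(P_tg)=\tfrac12\E\big(P_tg(Y_0)-P_tg(X_0)\big)^2\le\tfrac12\operatorname{Lip}(g)^2\,\E\|Z_t\|^2\le Be^{-2\gamma t},
\]
where $B<\infty$ does not depend on $t$. So the spectral measure of $g-\mu(g)$ for $-\cL$ gives no mass to $[0,\gamma)$. Such functions $g$ are dense in $L^2(\mu)$, and therefore $\gap\ge\gamma$. \qed

\subsection{A bound valid on all graphs}
\begin{lemma}\label{lem:connect}
The probability that $G_t$ is disconnected is at most $C/n$ in each of the following cases:
\begin{enumerate}[(a)]
\item $\lambda t\ge2\log n$;
\item $\kappa_K\le n^{-1/2}$ and $\lambda t\ge4K^{-1}\log n+2\log(12n\kappa_K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\subset\Lambda$ have $k$ elements, with $1\le k\le n/2$, and let $\partial S$ be its edge boundary. No edge of $\partial S$ rings by time $t$ with probability $e^{-t|\partial S|}$. We have
\[
|\partial S|=2\langle\ind_S,A\ind_S\rangle\ge2\lambda\|\Pi\ind_S\|^2\ge\lambda k .
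\]
In case (a), a union bound over $S$ gives $\sum_{k\ge1}n^{-k}\le2/n$.

In case (b), write $\kappa=\kappa_K$. If $k\le1/(4\kappa)$, then $\|\Pi_K\ind_S\|^2\le k/4$, and \eqref{eq:basic} gives $|\partial S|\ge K\lambda k/2$. These sets again contribute at most $\sum_{k\ge1}n^{-k}$. If $k>1/(4\kappa)$, there are at most $(3n/k)^k\le(12n\kappa)^k$ sets of size $k$, and each contributes at most $(12n\kappa)^{-2k}$. Their total is at most $\sum_{k>\sqrt n/4}12^{-k}\le C/n$.
\end{proof}

For an admissible initial condition $\eta$ and $X_0\sim\mu$, Lemma \ref{lem:eq} gives
\begin{equation}\label{eq:init}
\E\|\eta-X_0\|^2\le\E\|\eta-X_0\|_1^2\le Cn^2 .
\end{equation}

\begin{corollary}\label{cor:rough}
For large $n$, every connected graph satisfies $T(\gep)\le28\lambda^{-1}\log n$.
\end{corollary}

\begin{proof}
Let $t=26\lambda^{-1}\log n$. By \eqref{eq:C1}, \eqref{eq:init} and Markov's inequality, $D_{n^{-7}}(P^\eta_t)\le Cn^{16-52/3}$. Now apply Proposition \ref{prop:merge} and Lemma \ref{lem:connect}(a) over a further time $2\lambda^{-1}\log n$. This time is at most $n^3$ for large $n$.
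\end{proof}

\subsection{Proof of Proposition \ref{prop:merge}}
Take any coupling of $X_0\sim\mu$ and $Y_0\sim\nu$, independent of the clocks, and put $w=Y_0-X_0$. The two copies share their clocks, and we reveal all rings in $[0,t]$ in advance. If $\|w\|>n^{-7}$ or $G_t$ is disconnected, we couple the updates arbitrarily.

Otherwise, choose a spanning tree of $G_t$. Since $w$ has zero sum, there are unique numbers $\phi_e$, indexed by the edges of the tree, with $\sum_e\phi_eb_e=-w$. They satisfy $|\phi_e|\le\|w\|_1$. We try to make $Z=Y-X$ jump by $\phi_eb_e$ at the first ring of each tree edge $e$, and to leave it unchanged at every other ring. If all attempts succeed, then $Z_t=0$. Until the first failure, every coordinate of $Z$ is bounded by $n\|w\|_1\le n^{-11/2}$.

Consider a ring of $e=\{x,y\}$, and let $h$ be the value that we want $Z_x$ to take after it. Since $Z_x+Z_y$ is conserved, the attempt succeeds exactly when the new values satisfy $Y_x=X_x+h$. We use a maximal coupling of the laws of $X_x+h$ and $Y_x$. By Lemma \ref{lem:tv}, it fails with conditional probability at most
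\[
\big(|h|+|Z_x+Z_y|\big)M_e(X)\le3n^{-11/2}M_e(X),
\]
with $X$ and $Z$ evaluated just before the ring. After a failure we couple arbitrarily.

Each update has the correct conditional law for each copy. In particular, given the clocks, $X$ has law $\mu$ just before every ring. The expected number of rings is at most $n^5$. By Lemma \ref{lem:tail}, the probability of a failure is at most $Cn^{5-11/2}$. Taking the infimum over the initial coupling ends the proof. \qed

\section{Sharp upper bound on the mixing time}\label{sec:upper}

\subsection{Proof strategy}
Throughout this section we assume
\begin{equation}\label{eq:regime}
20\le K\le\log n,\qquad\kappa:=\kappa_K\le n^{-1/2}.
\end{equation}
Shortly after time $\log n/(2\lambda)$, the quantile coupling makes $\|Y-X\|$ small, but far from the value $n^{-7}$ required by Proposition \ref{prop:merge}. Waiting for that value would lose a constant factor. Instead we bias the updates of the stationary copy so as to cancel the slow modes of $Y-X$. The bias is spread over all edges and over one relaxation time, so it is almost invisible in total variation. The other modes decay $K$ times faster without help. Set
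\[
r_0:=\big(n\kappa\log^3n\big)^{-1/2},\qquad\tau:=\frac{5\log n}{2K\lambda},\qquad t_*:=\frac1\lambda+\tau .
\]

\begin{proposition}\label{prop:steer}
Assume \eqref{eq:regime}. For large $n$, all $r\in(0,r_0]$ and all $\nu$,
\[
D_{rn^{-1/8}}(\nu P_{t_*})\le D_r(\nu)+\frac{C}{\sqrt{\log n}} .
\]
\end{proposition}

A bounded number of applications of this estimate bridges the gap.

\subsection{Proof of Theorem \ref{th:mix}}
The lower bound in \eqref{eq:main} is \eqref{eq:lower}. If \eqref{eq:regime} fails, the parenthesis in \eqref{eq:main} is at least $\frac1{20}\log n$, and the upper bound follows from Corollary \ref{cor:rough}. So assume \eqref{eq:regime}, and let $\eta$ be an admissible initial condition.

\smallskip
\noindent\textit{Step 1: contraction.} Define $t_0$ by
\[
2\lambda t_0=\log n+2\log(n\kappa)+4\log\log n .
\]
For large $n$ we have $\log n\le2\lambda t_0\le3\log n$. Hence $2\lambda_Kt_0\ge2\lambda t_0-30\kappa\log n\ge2\lambda t_0-1$, and $e^{-2K\lambda t_0/5}\le n^{-4}$. Run the quantile coupling from $Y_0=\eta$ and $X_0\sim\mu$. By \eqref{eq:C2} and \eqref{eq:init},
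\[
\E\|Z_{t_0}\|^2\le Cn^2\big(\kappa e^{-2\lambda t_0}+n^{-4}\big)\le\frac{Cr_0^2}{\log n}.
\]
Markov's inequality gives $D_{r_0}(P^\eta_{t_0})\le C/\log n$.

\smallskip
\noindent\textit{Step 2: steering.} Apply Proposition \ref{prop:steer} $56$ times. As $r_0\le1$, we obtain
\[
D_{n^{-7}}\big(P^\eta_{t_0+56t_*}\big)\le C/\sqrt{\log n}.
\]

\smallskip
\noindent\textit{Step 3: merging.} Let $\lambda t_1=4K^{-1}\log n+2\log(12n\kappa)$, so that $t_1\le n^3$ for large $n$. Proposition \ref{prop:merge} and Lemma \ref{lem:connect}(b) yield
\[
d(t_0+56t_*+t_1)\le C/\sqrt{\log n}\le\gep
\]
for large $n$. The quantity $2\lambda(t_0+56t_*+t_1)-\log n$ is at most an absolute constant times the parenthesis in \eqref{eq:main}. This proves \eqref{eq:main}.

For the last assertion of the theorem, divide by $\log n$, let $n\to\infty$ and then let $K\to\infty$. \qed

\subsection{Proof of Proposition \ref{prop:steer}}
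Let $A^{-1}$ denote the inverse of $A$ on vectors of zero sum. For such a vector $w$, define
\begin{equation}\label{eq:current}
f_t:=-\lambda\,e^{-tA}\Pi_Kw\,\ind_{\{t\le1/\lambda\}},\qquad J^w_e(t):=\tfrac12\langle b_e,A^{-1}f_t\rangle .
\end{equation}
Then $\sum_eJ^w_e(t)b_e=f_t$, in agreement with the notation of Lemma \ref{lem:compare}. Moreover
\begin{equation}\label{eq:Jbounds}
\sum_eJ_e^w(t)^2=\tfrac12\langle f_t,A^{-1}f_t\rangle\le\tfrac\lambda2\|w\|^2,\qquad|J^w_e(t)|\le\tfrac12\|w\|\,\|\Pi_Kb_e\| .
\end{equation}
The next lemma shows that this current shrinks a splitting process by a power of $n$.

\begin{lemma}\label{lem:shrink}
Every splitting process with initial value $w$ and current $J^w$ satisfies
\[
\E\|Z_{t_*}\|^2\le C\kappa\|w\|^2 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:steer} assuming Lemma \ref{lem:shrink}]
Take any coupling of $X_0\sim\mu$ and $Y_0\sim\nu$, independent of the clocks and of the uniform variables. Put $w=Y_0-X_0$. Let $J=J^w$ if $\|w\|\le r$, and $J\equiv0$ otherwise. By \eqref{eq:Jbounds},
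\[
|J_e(t)|\le j_e:=r_0\big(\|\Pi_Kb_e\|+n^{-2}\big).
\]
The numbers $j_e$ are deterministic, and they lie in $[n^{-3},1]$ for large $n$. We have $\sum_e\|\Pi_Kb_e\|^2=2\tr(\Pi_KA)\le2K\lambda n\kappa$ and $|E|n^{-4}\le\lambda$. Therefore
\begin{equation}\label{eq:jsum}
\frac1\lambda\sum_ej_e^2\le6r_0^2Kn\kappa\le\frac6{\log^2n}.
\end{equation}

\smallskip
\noindent\textit{The steered coupling.} Let $Y$ be the usual dynamics, driven by the uniform variables. We define $X$ on $[0,t_*]$ with the same clocks and the same variables. Suppose that $e$ rings at time $t$, and put $s=\langle a_e,X_{t-}\rangle$. Call the ring \emph{bad} if $t\le1/\lambda$ and $j_eM(s)>1/100$. At a bad ring, the outcome for $X$ is $q_s(U)$. At any other ring it is
\[
q_s(U)-\zeta,\qquad\zeta:=\zeta_{s,J_e(t)}(q_s(U)),
\]
with the function of Lemma \ref{lem:push}. Note that $\zeta=0$ when $J_e(t)=0$. The process $X$ stays in $\Omega$. Let $\mathcal B$ be the event that some ring is bad.

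\smallskip
\noindent\textit{The cost of steering.} Let $\widetilde{\mathbf P}$ be the joint law of $(X_0,Y_0)$, the clocks and the trajectory of $X$. Let $\mathbf P$ be the law of the same objects when all outcomes for $X$ are drawn from $\rho_s$. Given $(X_0,Y_0)$ and the clocks, $X$ is a Markov chain under both laws, because $J$ depends only on $w$. Under $\mathbf P$, given the clocks, $X$ has law $\mu$ just before each ring.

The two transition kernels differ only at rings in $[0,1/\lambda]$ that are not bad. There Lemma \ref{lem:push} bounds their relative entropy by $C\min\{j_e^2M_e^2,1\}$. The indicator that a ring is bad obeys the same bound. The chain rule for relative entropy, Lemma \ref{lem:tail} and \eqref{eq:jsum} now give
\[
H(\mathbf P\,|\,\widetilde{\mathbf P})+\mathbf P(\mathcal B)\le\frac C\lambda\sum_e\mu\big(\min\{j_e^2M_e^2,1\}\big)\le\frac{C\log n}\lambda\sum_ej_e^2\le\frac C{\log n}.
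\]
By Pinsker's inequality, in the steered coupling
\begin{equation}\label{eq:cost}
\|\mathrm{Law}(X_{t_*})-\mu\|_{TV}+\P(\mathcal B)\le C/\sqrt{\log n}.
\end{equation}

\smallskip
\noindent\textit{The effect of steering.} Define $Z$ by $Z_0=w$ and the jump rule of Definition \ref{def:split}, with the following choices. The variable $\xi$ is given by \eqref{eq:xi}, with $s,s'$ read from $X,Y$. The variable $\zeta$ is as above at rings that are not bad, and $\zeta=J_e(t)$ at bad rings. Given $(X_0,Y_0)$, this is a splitting process with current $J$. Outside $\mathcal B$ it coincides with $Y-X$. Lemma \ref{lem:shrink} and Markov's inequality give
\[
\P\big(\|Y_{t_*}-X_{t_*}\|>rn^{-1/8}\big)\le\P(\|w\|>r)+\P(\mathcal B)+C\kappa n^{1/4},
\]
and $\kappa n^{1/4}\le n^{-1/4}$ by \eqref{eq:regime}.

By \eqref{eq:cost}, on an enlarged probability space there is a variable of law $\mu$ that equals $X_{t_*}$ outside an event of probability $C/\sqrt{\log n}$. Since $Y_{t_*}$ has law $\nu P_{t_*}$, taking the infimum over the initial coupling proves the proposition.
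\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shrink}]
We apply Lemma \ref{lem:compare} with the enlarged parameters, so that $\E\|Z_{t_*}\|^2\le3\tr(\Pi\Theta_{t_*})$. For $t\le1/\lambda$, the solution of $\dot z=-Az+f$ is
\[
z_t=e^{-tA}\big(w-\lambda t\,\Pi_Kw\big).
\]
In particular $\Pi_Kz_{1/\lambda}=0$. Each spectral component of $z_t$ is that of $e^{-tA}w$ times a number in $[0,1]$. Hence
\begin{equation}\label{eq:zbounds}
\|z_t\|\le\|w\|,\qquad\int_0^{1/\lambda}\langle z_t,Az_t\rangle\dd t\le\tfrac12\|w\|^2 .
\end{equation}

For $t\le1/\lambda$ write $\Theta_t=z_tz_t^\tp+B_t$. Then $B_0=-\frac23\diag(ww^\tp)\preceq0$. By \eqref{eq:Theta}, $\dot B=\cG B+N_t$, where
\[
N_t=\sum_e\langle b_e,z_t\rangle^2\big(\alpha\,b_eb_e^\tp+\beta\,a_ea_e^\tp\big)-\tfrac23\diag\big(f_tz_t^\tp+z_tf_t^\tp\big)+726\sum_eJ^w_e(t)^2\,\cJ^{-1}(b_eb_e^\tp).
\]
For $e=\{x,y\}$, each of $a_ea_e^\tp$, $b_eb_e^\tp$ and $\cJ^{-1}(b_eb_e^\tp)$ is at most $2(\ind_x\ind_x^\tp+\ind_y\ind_y^\tp)$. So $N_t\preceq N_t^+$ for a nonnegative \emph{diagonal} matrix $N_t^+$ with
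\[
\tr N_t^+\le C\Big(\langle z_t,Az_t\rangle+\|f_t\|\,\|z_t\|+\sum_eJ^w_e(t)^2\Big).
\]
By \eqref{eq:Jbounds}, \eqref{eq:zbounds} and $\|f_t\|\le\lambda\|w\|$, we have $\int_0^{1/\lambda}\tr N_t^+\dd t\le C\|w\|^2$.

After time $1/\lambda$ the source in \eqref{eq:Theta} vanishes. Duhamel's formula and Lemma \ref{lem:algebra} give
\begin{equation}\label{eq:duhamel}
\Theta_{t_*}\preceq e^{\tau\cG}\big(z_{1/\lambda}z_{1/\lambda}^\tp\big)+\int_0^{1/\lambda}e^{(t_*-t)\cG}N_t^+\dd t .
\end{equation}
Our choice of $\tau$ ensures $e^{-2K\lambda\tau/5}=1/n\le\kappa$. So for $u\ge\tau$ and $S\succeq0$, \eqref{eq:S3} reads
\[
\tr\big(\Pi e^{u\cG}S\big)\le2\tr(\Pi_KS)+21\kappa\tr S .
\]
For $S=z_{1/\lambda}z_{1/\lambda}^\tp$ the first term on the right is zero. For a diagonal $S$ it is at most $2\kappa\tr S$, by \eqref{eq:kappa}. Inserting these bounds in \eqref{eq:duhamel} yields $\tr(\Pi\Theta_{t_*})\le C\kappa\|w\|^2$.
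\end{proof}

\end{document}
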